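\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\cl}[1]{\overline{\{#1\}}}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

\title[Singular Lipschitz free boundaries]{On singular Lipschitz free boundaries\\ in the Alt--Phillips problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lipschitz free boundaries are smooth in the cavitation problem and in the obstacle problem. We prove that this principle fails for the Alt--Phillips problem, which interpolates between the two, and that it fails for energy minimizers. For every exponent $\gamma<2/3$ close enough to $2/3$, there is a global minimizer in $\R^6$ whose contact set is a convex circular cone. For viscosity solutions, the same phenomenon occurs in $\R^3$, for every $\gamma\in(0,1)$.
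\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We show that a free boundary obtained by minimizing energy may be a Lipschitz graph, even the boundary of a convex set, and still fail to be differentiable. The energies in question have the form
\begin{equation}\label{energy}
J(v,\mathcal O)\coloneqq\int_{\mathcal O}\frac12|Dv|^2+\delta\,(v^+)^{\gamma}\,dx,\qquad 0<\gamma<1,\quad\delta>0.
\end{equation}
Their non-negative minimizers solve the singular equation
\[
\Delta u=\delta\gamma\,u^{\gamma-1}\quad\text{in }\{u>0\},\qquad Du=0\quad\text{on }\partial\{u>0\},
\]
which models the density of a reactant in a porous catalyst. The contact set $\{u=0\}$ is the dead core of the reaction.

The study of \eqref{energy} goes back to Phillips \cite{P} and Alt and Phillips \cite{AP}. The model joins the cavitation problem \cite{AC}, where $\gamma=0$, to the obstacle problem, where $\gamma=1$. Flat free boundaries are smooth \cite{AP,DSS,RR}. Ara\'ujo, Sobral, Teixeira and Urbano \cite{ASTU} let $\gamma$ and $\delta$ vary in space and proved $C^{1,\alpha}$ regularity outside a small singular set. In their theory, blow-ups are minimizing cones for the frozen exponent. The geometry of the singular set is thus governed by the constant exponent case.

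At both ends of the family, there is a second regularity theorem, which requires no smallness: \emph{Lipschitz free boundaries are smooth}. This is due to Caffarelli, in \cite{C87} for $\gamma=0$ (see also \cite{DS}) and in \cite{C77} for $\gamma=1$. It mirrors the smoothness of Lipschitz minimal graphs \cite{G1}. For $1<\gamma<2$, a non-flat cone has a contact set of measure zero \cite{B,WY}, so Lipschitz singularities are excluded there as well.

For $0<\gamma<1$, the known results are compatible with this principle. Stable cones in $\R^3$ are flat if $\gamma\le2/3$, by a theorem of Fern\'andez-Real \cite{FR}; see \cite{KS} for axially symmetric cones in higher dimensions. For $\gamma$ close to $1$, Savin and Yu \cite{SY} found singular minimizing cones, whose contact sets are linear subspaces or double cones. Neither type has a Lipschitz graph as its free boundary.

The main result of this paper, Theorem \ref{main}, is that the principle is false.

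\begin{quote}
\emph{There is $\gamma_0<2/3$ such that, for every $\gamma\in(\gamma_0,2/3)$, the functional \eqref{energy} has a homogeneous global minimizer $u$ in $\R^6$ with
\[
\{u=0\}=\{(y,z)\in\R^5\times\R\colon z\le-L|y|\},\qquad\text{for some }L>0.
\]}
\end{quote}

\noindent For $\gamma=0$, by contrast, all minimizing free boundaries in $\R^6$ are smooth \cite{OAI}. We also prove, in Theorem \ref{all gamma}, that viscosity solutions with such a contact set exist for every $\gamma\in(0,1)$ and in every dimension $n\ge3$.

The example comes from a coincidence at $\gamma=2/3$. At this exponent, the radial cone in $\R^5$ loses stability \cite{SY}. At the same exponent, the cylinder over it in $\R^6$ carries a Jacobi field with the homogeneity of the cone, namely
\begin{equation}\label{jacobi}
|y|^{-3/2}\left(z^3-\tfrac32z|y|^2\right).
\end{equation}
This field is odd in $z$. Adding a small multiple of it lifts the cylinder off zero along one half of the axis, and opens a dead core along the other half. There is a logarithmic obstruction to completing this picture to an exact solution, and we remove it by lowering $\gamma$. The resulting cone is increasing in $z$ near its free boundary, but not in any neighbourhood of the vertex. This is why arguments based on cones of monotone directions cannot be applied to it.

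Several of our tools have precedents. A cubic Jacobi field like \eqref{jacobi}, with a logarithmic obstruction, plays a central role in Sz\'ekelyhidi's work on the cylinder over the Simons cone \cite{Sz}. Producing cones from spiralling solutions of an ODE goes back to Hsiang \cite{H}, and the cone in \cite{SY} is also built by matching. Minimality is proved by sliding barriers, as in \cite{DJ,SY}. Our barriers cannot be small perturbations of the cylinder near its axis, because the cylinder is unstable. We build them from translates of the cone itself, with a variable shift in the spirit of \cite{C87}.

The paper is structured in the following way. Section \ref{prelim} fixes the setting and collects comparison lemmas, including one at the vertex of a cone. In Section \ref{cones}, we construct cones with a convex contact set and settle the case of viscosity solutions. Section \ref{asymptotics} concerns dimension six and identifies the limit of these cones as $\gamma\nearrow2/3$. The barriers are built in Section \ref{barriers}, and minimality is proved in Section \ref{minimality}.

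Two questions are left open. Our $\gamma_0$ is not explicit, and we do not determine all exponents for which minimizing examples exist. We also do not know whether six is the lowest possible dimension; for $\gamma\le2/3$, it is at least four by \cite{FR}.

\section{Preliminary results}\label{prelim}

\subsection{Mathematical setup}

The parameters $\gamma\in(0,1)$ and $\delta>0$ are constant. We put
\[
\beta\coloneqq\frac2{2-\gamma},\qquad\kappa\coloneqq\delta\gamma,\qquad f(v)\coloneqq\kappa v^{\gamma-1},\qquad\varrho^2\coloneqq\frac{\kappa}{\beta(\beta-1)}.
\]
We deal with continuous functions $v\ge0$ such that
\begin{equation}\label{pde}
\Delta v=f(v)\quad\text{in }\{v>0\},
\end{equation}
and write $F(v)\coloneqq\partial\{v>0\}$. In terms of $w=v^{1/\beta}$, the equation reads
\begin{equation}\label{pde w}
w\Delta w=(\beta-1)\left(\varrho^2-|Dw|^2\right)\quad\text{in }\{w>0\}.
\end{equation}

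A \emph{global minimizer} minimizes \eqref{energy} in every ball, among all $H^1$ functions with the same trace. We use the following classical facts. For a non-negative Lipschitz boundary datum on a ball, there is a minimizer $v\ge0$ \cite[Proposition 2.1]{ASTU}. It is continuous up to the boundary \cite[Chapter 7]{G2}, solves \eqref{pde}, and is locally $C^{1,\beta-1}$ (see \cite{P} or \cite[Theorem 2.1]{ASTU}). In particular, near each interior point $x_0$ with $v(x_0)=0$,
\begin{equation}\label{growth}
v(x)\le C|x-x_0|^\beta.
\end{equation}

\begin{definition}
A \emph{classical cone} is a $\beta$-homogeneous solution $u\not\equiv0$ of \eqref{pde} in $\R^n$ that has the form $(\psi^+)^\beta$, with $\psi$ smooth, near each point of $\cl{u>0}\setminus\{0\}$.
\end{definition}

A classical cone is of class $C^1$. Since it is homogeneous,
\begin{equation}\label{cone bounds}
|x|^{-2}u+|x|^{-1}|Du|\le C|x|^{\beta-2}\le C'f(u)\quad\text{in }\{u>0\}.
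\end{equation}

\subsection{Scaling}

The problem is invariant under
\[
v_\lambda(x)\coloneqq\lambda^\beta v(x/\lambda).
\]
Multiplying $v$ by a constant changes only $\delta$, so we may give $\delta$ any convenient value.

\begin{definition}
We call $W$ a \emph{supersolution at} $x_0\in\cl{W>0}$ if, near $x_0$, we have $W=(\psi^+)^\beta$ with $\psi\in C^2$, and $\Delta W\le f(W)$ in $\{W>0\}$. It is \emph{strict} if $\Delta W\le\theta f(W)$ there, for some $\theta<1$. Subsolutions and strict subsolutions are defined with the reverse inequalities and $\theta>1$.
\end{definition}

Since $\theta f(W)=\theta^{2-\gamma}f(\theta W)$, multiplying a supersolution by $\theta\in(0,1)$ makes it strict. So does multiplying a subsolution by $\theta>1$.

\subsection{Non-degeneracy and the free boundary condition}

If $v$ solves \eqref{pde}, then $\Delta(v^{2-\gamma})\ge(2-\gamma)\kappa$ in $\{v>0\}$. As in \cite[Theorem 2.2]{ASTU}, the maximum principle gives
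\begin{equation}\label{nondeg}
\max_{\partial B_\rho(x_0)}v\ge c\rho^\beta\qquad\text{for }x_0\in\cl{v>0}.
\end{equation}
The next lemma is the viscosity free boundary condition of \cite{DSS}. We include a proof because we need it for functions that are not minimizers.

\begin{lemma}\label{fb}
Let $v$ solve \eqref{pde} near $x_0\in F(v)$, let $w=v^{1/\beta}$, and let $\psi\in C^2$ vanish at $x_0$.
\begin{enumerate}
\item[(a)] If $w\le\psi^+$ near $x_0$, then $|D\psi(x_0)|\ge\varrho$.
\item[(b)] If $\psi^+\le w\le C|x-x_0|$ near $x_0$, then $|D\psi(x_0)|\le\varrho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $x_0=0$. In both cases we argue by contradiction, choosing first a small $\rho>0$ and then a small $\eta>0$. The constants below do not depend on $\rho$ or $\eta$.

(a) Consider $G=w^{1-\eta}-\psi-|x|^2$ on $\cl{w>0}\cap\overline B_\rho$, where $w\le\psi$. It is negative on $\partial B_\rho$, non-positive where $w=0$, and positive somewhere by \eqref{nondeg}. So it has a maximum at a point of $B_\rho\cap\{w>0\}$. There, $w\le C\rho\le1$ and
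\[
(1-\eta)|Dw|\le|D\psi+2x|.
\]
Hence $|Dw|^2\le\varrho^2-c$, and \eqref{pde w} yields
\[
\Delta w^{1-\eta}=(1-\eta)w^{-1-\eta}\left(w\Delta w-\eta|Dw|^2\right)\ge\frac c\rho.
\]
This contradicts $\Delta G\le0$.

(b) Consider $G=\psi-w^{1+\eta}-|x|^2$ on $\overline B_\rho$. It is negative on $\partial B_\rho$, and positive at small positive multiples of $D\psi(0)$. At a maximum point, $\psi>0$, so $0<w\le C\rho\le1$. Moreover, $(1+\eta)|Dw|\ge|D\psi-2x|$, whence $|Dw|^2\ge\varrho^2+c$. Therefore
\[
\Delta w^{1+\eta}=(1+\eta)w^{\eta-1}\left(w\Delta w+\eta|Dw|^2\right)\le-c\rho^{-1/2},
\]
which again contradicts $\Delta G\le0$.
\end{proof}

\begin{lemma}\label{touch}
\textup{(a)} Let $v$ solve \eqref{pde} near $x_0\in\cl{v>0}$. If $W$ is a strict supersolution at $x_0$ and $v\le W$ nearby, then $v(x_0)<W(x_0)$.

\textup{(b)} Let $v$ be a minimizer near $x_0$. If $W$ is a strict subsolution at $x_0$ and $v\ge W$ nearby, then $v(x_0)>W(x_0)$.
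\end{lemma}

\begin{proof}
Suppose $v(x_0)=W(x_0)$. If this value is positive, comparing Laplacians gives a contradiction. Otherwise, write $W=(\psi^+)^\beta$. In case (a), we have
\[
\psi\Delta\psi+(\beta-1)|D\psi|^2\le\theta(\beta-1)\varrho^2\quad\text{in }\{\psi>0\}.
\]
Letting $x\to x_0$ gives $|D\psi(x_0)|<\varrho$, against Lemma \ref{fb}. Case (b) is the same, with the help of \eqref{growth}.
\end{proof}

\subsection{Comparison at the vertex}

\begin{lemma}\label{vertex}
Let $u$ be a classical cone.
\begin{enumerate}
\item[(a)] If $v$ solves \eqref{pde} near $0\in\cl{v>0}$ and $\theta<1$, then $v\le\theta u$ cannot hold in a neighbourhood of $0$.
\item[(b)] If $v$ is a minimizer near $0$, $v(0)=0$ and $\theta>1$, then $v\ge\theta u$ cannot hold in a neighbourhood of $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the inequality holds in $B_\rho$, and fix $\theta'$ strictly between $\theta$ and $1$. Let
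\[
g(x)\coloneqq\cosh\left(\eta\log\frac{|x|}{\rho_0}\right),\qquad0<\rho_0<\rho.
\]
If $\tilde g$ is a positive multiple of $g$ or of $1/g$, then \eqref{cone bounds} gives
\[
\Delta(\tilde gu)=\tilde g^{\,2-\gamma}\,(1+O(\eta))\,f(\tilde gu)\quad\text{in }\{u>0\}.
\]
Fix $\eta>0$ small, depending only on $u$ and $\theta'$.

(a) Let $m$ be the least number such that $v\le mgu$ in $B_\rho\setminus\{0\}$. Applying \eqref{nondeg} on $\partial B_{\rho_0}$, we get $c\le m\le\theta$, with $c>0$ independent of $\rho_0$. If $\rho_0$ is small, the annulus $\mathcal A=\{mg\le\theta'\}$ is therefore a compact subset of $B_\rho\setminus\{0\}$. The function $mgu$ is a strict supersolution at each point of $\mathcal A\cap\cl{u>0}$. By Lemma \ref{touch}, $v<mgu$ on the compact set $\mathcal A\cap\cl{v>0}$. Outside $\mathcal A$, we have $v\le(\theta/\theta')\,mgu$. So $m$ can be decreased, a contradiction.

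(b) Let $m$ be the largest number such that $v\ge mu/g$ in $B_\rho\setminus\{0\}$. By \eqref{growth}, $\theta\le m\le C$. Repeat the argument with $\mathcal A=\{m/g\ge\theta'\}$ and the compact set $\mathcal A\cap\cl{u>0}$.
\end{proof}

\section{Cones with a convex contact set}\label{cones}

We write $x=(y,z)\in\R^k\times\R$ and $r=|y|$. We normalize $\delta$ so that $\kappa=\beta(\beta+k-2)$, which makes the cylinder $r^\beta$ a solution of \eqref{pde}. Set
\[
\nu\coloneqq\beta+\frac{k-2}2,\qquad\omega^2\coloneqq\frac{2\kappa}\beta-\nu^2.
\]
Two cases will be used:
\[
k=2,\quad\omega^2=\beta(2-\beta);\qquad\qquad k=5,\quad\gamma\le\tfrac23,\quad\omega^2=(3-\nu)(1+\nu).
\]
In both, $\nu>1$. Moreover $\omega>0$, except when $k=5$ and $\gamma=2/3$. The exponent ranges over a compact interval $I$ of admissible values, and constants are uniform on $I$.

\subsection{Two families of profiles}

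For $r>0$, define $t\in\R$ by $\sinh t=-z/r$. Then
\begin{equation}\label{t}
\frac r{|x|}=\sech t,\qquad\partial_zt=-\frac1{|x|},\qquad r\,\partial_rt=\frac z{|x|}=-\tanh t.
\end{equation}
A positive function $r^\beta U(t)$ solves \eqref{pde} if and only if
\begin{equation}\label{ode t}
U''-2\nu\tanh t\;U'+\kappa\left(U-U^{\gamma-1}\right)=0.
\end{equation}
This equation is even in $t$, so we work on $t\le0$. With $\tau=t+T$, it becomes
\begin{equation}\label{ode}
U''+2\nu\,\mathsf c\,U'+\kappa\left(U-U^{\gamma-1}\right)=0,\qquad\mathsf c\coloneqq\tanh(T-\tau),\quad\tau\le T.
\end{equation}
We allow $T=\infty$, in which case $\mathsf c\equiv1$.

\begin{lemma}\label{profiles}
There is $T_0>1$ such that, for $\gamma\in I$ and $T\in[T_0,\infty]$, equation \eqref{ode} has positive solutions $N_T$, defined for $\tau\le T$, and $S_T$, defined for $0<\tau\le T$, with the following properties.
\begin{enumerate}
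\item[(i)] $N_T(\tau)=e^{-\beta\tau}\,\mathsf n(e^\tau)$, where $\mathsf n$ is smooth and even, and $\mathsf n(0)=1$.
\item[(ii)] $S_T=X^\beta$, where $X$ is smooth up to $\tau=0$, $X(0)=0$ and $X'(0)=\varrho$.
\item[(iii)] On bounded intervals, $\mathsf n$ and $X$ depend smoothly on $(\gamma,e^{-2T})$.
\item[(iv)] Both solutions satisfy $U\ge c$ and $|U-1|+|U'|\le Ce^{-\tau}$ for $1\le\tau\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $\rho=e^\tau$, the equation for $\mathsf n$ is
\[
\mathsf n''+\frac{k-1}\rho\,\mathsf n'=f(\mathsf n)+\frac{4\nu e^{-2T}}{1+e^{-2T}\rho^2}\left(\rho\,\mathsf n'-\beta\,\mathsf n\right).
\]
With $\mathsf n(0)=1$ and $\mathsf n'(0)=0$, this is a standard radial initial value problem. The equation for $X$ is
\begin{equation}\label{ode X}
XX''+(\beta-1)\left(X'^2-\varrho^2\right)+2\nu\,\mathsf c\,XX'+\frac\kappa\beta X^2=0.
\end{equation}
Regard $\Pi=X'$ and $\tau$ as functions of $X$. Then \eqref{ode X} and (ii) amount to
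\begin{align*}
\Pi(X)^2&=\varrho^2-X\int_0^1s^{2\beta-2}\left(4\nu\,\mathsf c(\tau(sX))\,\Pi(sX)+\frac{2\kappa}\beta sX\right)ds,\\
\tau(X)&=\int_0^X\frac{ds}{\Pi(s)}.
\end{align*}
On a short interval $[0,X_0]$, the contraction principle gives a smooth solution, depending smoothly on the parameters.

Let $T=\infty$. The energy
\[
\frac12U'^2+\kappa\left(\frac{U^2}2-\frac{U^\gamma}\gamma\right)
\]
has derivative $-2\nu U'^2$. For $S_\infty$, it starts at zero and becomes negative, which keeps $S_\infty$ away from zero for $\tau\ge1$. For $N_\infty$, the function $\mathsf n(|y|)$ is a radially increasing entire solution of \eqref{pde} in $\R^k$, and \eqref{nondeg} gives $N_\infty\ge c$. In both cases, $(U,U')$ is bounded for $\tau\ge1$. By LaSalle's principle, it converges to the only equilibrium, $(1,0)$.

The linearization at this point has eigenvalues $-\nu\pm i\omega$. Since $\nu>1$, a quadratic Lyapunov function provides a neighbourhood of $(1,0)$ and a number $L$ with this property: a solution of \eqref{ode} that enters the neighbourhood approaches $(1,0)$ at the rate $e^{-\tau}$, as long as $\tau\le T-L$. By continuous dependence, $N_T$ and $S_T$ enter it at a fixed time when $T$ is large. Gronwall's inequality on $[T-L,T]$ completes the proof.
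\end{proof}

Since $e^t=r/(|x|+z)$, we have
\[
r^\beta N_T(t+T)=e^{-\beta T}(|x|+z)^\beta\,\mathsf n\left(\frac{e^Tr}{|x|+z}\right).
\]
This function is smooth and positive across the half-axis $\{r=0,\ z>0\}$. The profile $S_T$, on the other hand, produces a smooth free boundary.

\subsection{Matching}

Associate with the two profiles the functions
\[
h\coloneqq\sech^\nu(\tau-T)\,(N_T-1)\qquad\text{and}\qquad h\coloneqq\sech^\nu(\tau-T)\,(1-S_T).
\]
Each solves a linear equation
\begin{equation}\label{ode h}
h''+qh=0,\qquad q=\omega^2+\nu(\nu+1)\sech^2(\tau-T)+b(\tau),
\end{equation}
where, with $U$ the corresponding profile,
\begin{equation}\label{b}
b\coloneqq\kappa\,\frac{U-U^{\gamma-1}}{U-1}-\frac{2\kappa}\beta,\qquad|b|\le Ce^{-\tau}\quad\text{on }[1,T].
\end{equation}
Since $U\not\equiv1$, the vector $(h',h)$ never vanishes. Let $\vartheta(\tau)$ be its polar angle, chosen continuously in $(\tau,\gamma,T)$. It satisfies
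\begin{equation}\label{angle}
\vartheta'=\cos^2\vartheta+q\sin^2\vartheta\ge\min\{1,\omega^2\}-Ce^{-\tau}.
\end{equation}
We denote the length and the angle of $(h',h)$ at $\tau=T$ by $A_N(T)$, $\Theta_N(T)$ for the first profile, and by $A_S(T)$, $\Theta_S(T)$ for the second. They are continuous in $(\gamma,T)$, and
\begin{equation}\label{spiral}
0<A_N,A_S\le Ce^{-T};\qquad\Theta_N,\Theta_S\to\infty\ \text{ as }T\to\infty,\ \text{ if }\omega>0.
\end{equation}

\begin{lemma}\label{matching}
Let $\omega>0$, $m\in\mathbb N$ and $0<A<\min\{A_N(T_0),A_S(T_0)\}$. Assume that
\begin{equation}\label{order}
\Theta_N(T)+\Theta_S(T')<2\pi m\qquad\text{whenever }A_N(T)=A_S(T')=A.
\end{equation}
Then there are $T,T'\ge T_0$ such that
\begin{equation}\label{match}
A_N(T)=A_S(T')\le A,\qquad\Theta_N(T)+\Theta_S(T')=2\pi m.
\end{equation}
For these values,
\begin{equation}\label{cone}
u(x)\coloneqq\begin{cases}
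r^\beta N_T(T+t),&t\le0,\\
r^\beta S_{T'}(T'-t),&0\le t<T',\\
0,&t\ge T'
\end{cases}
\end{equation}
extends to a classical cone in $\R^{k+1}$, with $\{u=0\}=\{z\le-r\sinh T'\}$.
\end{lemma}

\begin{proof}
By \eqref{spiral}, there is $A'<A$ such that $\Theta_N+\Theta_S>2\pi m$ whenever both lengths equal $A'$. The planar curves
\[
T\mapsto(A_N(T),\Theta_N(T))\qquad\text{and}\qquad T\mapsto(A_S(T),2\pi m-\Theta_S(T))
\]
contain arcs that cross the strip $[A',A]\times\R$ from one side to the other. The endpoints of these arcs are in opposite orders on the two sides. The arcs therefore meet, which is \eqref{match}.

By \eqref{match}, the two functions $h$ have opposite values and equal derivatives at their right endpoints. This says that the first two branches of \eqref{cone} agree to first order at $t=0$. So they form one solution of \eqref{ode t}, and Lemma \ref{profiles} gives the rest.
\end{proof}

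\begin{theorem}\label{all gamma}
Let $\gamma\in(0,1)$. There are arbitrarily large $L$ for which a classical cone in $\R^3$ has contact set $\{z\le-L|y|\}$. These cones, and their trivial extensions to $\R^n$, satisfy the viscosity conditions \textup{(a)} and \textup{(b)} of Lemma \ref{fb} at every free boundary point.
\end{theorem}

\begin{proof}
Take $k=2$ and any small $A$. By \eqref{spiral}, the pairs $(T,T')$ in \eqref{order} form a compact set. Hence \eqref{order} holds for large $m$, and Lemma \ref{matching} applies. As $A\to0$, we have $T'\to\infty$. Finally, $u^{1/\beta}$ is Lipschitz, so Lemma \ref{fb} applies at all free boundary points, including the vertex.
\end{proof}

\section{Asymptotics near the exponent $2/3$}\label{asymptotics}

From now on, $k=5$ and $\gamma\le2/3$ is close to $2/3$. At $\gamma=2/3$,
\[
\beta=\frac32,\qquad\kappa=\frac{27}4,\qquad\varrho=\nu=3,\qquad\omega=0.
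\]
It is convenient to rescale $h$ as
\[
\hat h\coloneqq2^{-\nu}e^{\nu T}h=\pm e^{\nu\tau}\left(1+e^{2\tau-2T}\right)^{-\nu}(U-1),
\]
which makes sense also for $T=\infty$.

\begin{lemma}\label{limit profiles}
Let $\gamma=2/3$ and $T=\infty$. For both profiles, $\hat h>0$ and
\[
\hat h'(\tau)=c_*+O(\tau e^{-\tau})\qquad\text{for }\tau\ge1.
\]
For $S_\infty$, we have $X=1-e^{-3\tau}$, $c_*=0$ and $\hat h\to3/2$. For $N_\infty$, we have $c_*>0$, $N_\infty'<0$ and $N_\infty''/N_\infty'>-3$.
\end{lemma}

\begin{proof}
Substitution shows that $1-e^{-3\tau}$ solves \eqref{ode X}. This gives the claims on $S_\infty$.

For $N_\infty$, the function $\hat h$ behaves like $e^{3\tau/2}$ as $\tau\to-\infty$, and solves $\hat h''=-b\hat h$. Since $U-U^{\gamma-1}$ is concave, $b\le0$ wherever $U>1$. Hence $\hat h$ stays positive, increasing and convex. By \eqref{b} and Gronwall's inequality, $\hat h\le C\tau$ for $\tau\ge1$. So $\hat h'$ has a finite positive limit, reached at the stated rate.

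Finally, $g=-e^{3\tau}N_\infty'$ solves
\[
g''=\frac94\left(1-N_\infty^{\gamma-2}\right)g,
\]
and behaves like $\frac32e^{3\tau/2}$ as $\tau\to-\infty$. As $N_\infty>1$, both $g$ and $g'$ stay positive.
\end{proof}

Accordingly, we choose $\vartheta(1)\in(0,\pi)$ for both profiles. The model for \eqref{ode h} away from $\tau=0$ is
\begin{equation}\label{legendre}
P''+12\sech^2t\;P=0,\qquad P(t)\coloneqq P_3(-\tanh t),\quad P_3(s)=\tfrac12\left(5s^3-3s\right).
\end{equation}
The function $P$ is odd. It tends to $1$ as $t\to-\infty$, has exactly one negative zero, and satisfies $P'(0)=3/2$. Its angle $\vartheta_P$ thus increases from $\pi/2$ at $t=-\infty$ to $2\pi$ at $t=0$.

The next lemma is the logarithmic obstruction mentioned in the introduction.

\begin{lemma}\label{obstruction}
If $\gamma=2/3$, then \eqref{order} holds with $m=2$ for all small $A$.
\end{lemma}

\begin{proof}
Consider either profile, with $T$ large, and evaluate $P$ at $t=\tau-T$. Integrating \eqref{ode h} twice gives
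\[
\frac{|\hat h(\tau)|}\tau\le C+\int_1^\tau\left(s|b(s)|+12(T-s)\sech^2(T-s)\right)\frac{|\hat h(s)|}s\,ds.
\]
So $|\hat h|\le C\tau$ on $[1,T]$. The Wronskian $\mathcal W=\hat h'P-\hat hP'$ satisfies
\[
\mathcal W'=-b\hat hP=O(\tau e^{-\tau}).
\]
Let $\hat h_\infty$ be the function $\hat h$ for $T=\infty$. By Lemma \ref{profiles} and Gronwall's inequality,
\[
|\mathcal W(\tau)-\hat h_\infty'(\tau)|\le Ce^{C\tau-2T}.
\]
We use this with $\tau$ a small fixed multiple of $T$. Together with Lemma \ref{limit profiles}, it yields
\begin{equation}\label{wronskian}
\mathcal W(\tau)=c_*+O(\tau e^{-\tau})+O(e^{-cT})\qquad\text{on }[1,T].
\end{equation}

Fix $L$ with $P\ge1/2$ for $t\le-L$, and integrate $(\hat h/P)'=\mathcal W/P^2$ from a large fixed value of $\tau$. We find that $\hat h>0$ on $[1,T-L]$. Moreover, $\hat h(T-L)$ is comparable to $T$ for $N_T$, and to $1$ for $S_T$. In both cases, $\mathcal W/\hat h\to0$ at $\tau=T-L$, as $T\to\infty$. This means that $\vartheta(T-L)\to\vartheta_P(-L)$.

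On the remaining interval, of length $L$, equation \eqref{ode h} converges to \eqref{legendre}. Hence
\[
\Theta_N(T),\ \Theta_S(T)\to2\pi,\qquad A_N(T)\asymp Te^{-3T},\qquad A_S(T)\asymp e^{-3T}.
\]
Since $\mathcal W(T)=-\frac32\hat h(T)$, we get from \eqref{wronskian} that
\[
\sin\Theta_N(T)\le-\frac cT,\qquad|\sin\Theta_S(T')|\le Ce^{-cT'}.
\]
If $A_N(T)=A_S(T')$ is small, then $T$ is large and $T'/T$ is close to $1$. Thus $\Theta_N(T)+\Theta_S(T')<4\pi$.
\end{proof}

Fix a small $A$. By \eqref{spiral}, the pairs $(T,T')$ in \eqref{order} stay in a compact set, uniformly in $\gamma$. So \eqref{order} persists, with $m=2$, for all $\gamma<2/3$ close enough to $2/3$. For such $\gamma$, we have $\omega>0$, and Lemma \ref{matching} applies. Letting $A$ tend to zero slowly as $\gamma\nearrow2/3$, we obtain one cone $u=u_\gamma$ of the form \eqref{cone} for each $\gamma<2/3$ near $2/3$, with
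\begin{equation}\label{family}
\Theta_N(T)+\Theta_S(T')=4\pi,\qquad\varepsilon\coloneqq\tfrac23A_N(T)\to0,\qquad T,T'\to\infty.
\end{equation}
In the rest of the paper, $u$ denotes this cone, and limits are taken as $\gamma\nearrow2/3$.

\begin{proposition}\label{asymp}
\textup{(i)} In $\{r>0\}$, we have
\[
u=r^\beta+\varepsilon\,r^{-3/2}H_\gamma,
\]
where $H_\gamma$ is $\nu$-homogeneous and converges to $H\coloneqq z^3-\frac32zr^2$ in $C^1_{\rm loc}(\{r>0\})$.

\textup{(ii)} There is $\sigma_0>0$ such that, for $\gamma$ close enough to $2/3$,
\[
u_z>0\quad\text{and}\quad r\,u_{rz}\ge-2u_z\qquad\text{in }\{u>0\}\cap\{r\le\sigma_0|z|\}.
\]
\end{proposition}

\begin{proof}
Consider either profile, and write $T$ for its parameter. By \eqref{angle},
\begin{equation}\label{almost monotone}
\vartheta(\tau_2)\ge\vartheta(\tau_1)-Ce^{-\tau_1}\qquad\text{for }1\le\tau_1\le\tau_2\le T.
\end{equation}
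For fixed $\tau$, the angle $\vartheta(\tau)$ converges to that of the limit profile. By Lemma \ref{limit profiles}, the latter tends to $\pi/2$ as $\tau\to\infty$. Consequently,
\[
\liminf\vartheta(T+t)\ge\frac\pi2\qquad\text{for every }t\le0.
\]
In view of \eqref{family}, $\Theta_N$ and $\Theta_S$ are then bounded. Along a subsequence, $h(T+t)/\varepsilon$ converges in $C^1_{\rm loc}((-\infty,0])$ to a non-zero solution $h_*$ of \eqref{legendre}, whose angle satisfies $\vartheta_*\ge\pi/2$.

We claim that $\vartheta_*\ge\vartheta_P$. Otherwise, $\vartheta_*<\vartheta_P$ everywhere, because both solve the same first order equation. Then $h_*>0$ near $-\infty$, and the constant $h_*'P-h_*P'$ is positive. This forces $h_*/P\to-\infty$ as $t\to-\infty$, which is absurd.

So the limit angle at $t=0$ is at least $2\pi$ for both profiles. By \eqref{family}, it equals $2\pi$, and hence $h_*=P$. Since $P$ is odd, $\nu-\beta=3/2$ and $|x|^3P(t)=H$, this proves (i).

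We now know that $\vartheta(T-L)\to\vartheta_P(-L)$ for each $L$. Let $\eta>0$. By \eqref{almost monotone}, we can choose $L$ as large as we wish so that, for $\gamma$ close to $2/3$,
\[
\left|\vartheta-\frac\pi2\right|\le\eta\quad\text{and}\quad|b|+|1-\mathsf c|\le\eta\qquad\text{on }[L,T-L].
\]
On this interval, $h>0$ and
\[
\frac{U'}{U-1}=\frac{h'}h-\nu\mathsf c=-3+O(\eta).
\]
By \eqref{ode} and \eqref{b}, it follows that
\[
\frac{U''}{U'}=-2\nu\mathsf c-\left(\frac{2\kappa}\beta+b\right)\frac{U-1}{U'}=-3+O(\eta).
\]
Fix $\eta$ small and $L$ accordingly. We claim that, for $\tau\le T-L$,
\begin{equation}\label{signs}
N'<0,\qquad S'>0,\qquad\frac{U''}{U'}\ge-\frac{13}4.
\end{equation}
Only the range $\tau\le L$ remains. For $S$, we use $X\to1-e^{-3\tau}$ in $C^2([0,L])$ and
\[
\frac{S''}{S'}=\frac{X''}{X'}+(\beta-1)\frac{X'}X.
\]
For $N$, put $g=\rho\,\mathsf n'-\beta\,\mathsf n$. Then $N'=\rho^{-\beta}g$ and $N''/N'=-\beta+\rho g'/g$. The function $g$ converges in $C^1([0,e^L])$ to a negative limit, so Lemma \ref{limit profiles} gives the claim.

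Finally, let $|t|\ge L$ and $u>0$. By \eqref{t} and \eqref{signs},
\[
u_z=\frac{r^\beta|U'|}{|x|}>0,\qquad\frac{r\,u_{rz}}{u_z}=\beta-\sech^2t+\mathsf c\,\frac{U''}{U'}\ge-2.
\]
On the upper half-axis, $u_z=\beta u/z>0$. This proves (ii), with $\sigma_0=1/\sinh L$.
\end{proof}

\section{Construction of barriers}\label{barriers}

Let $e$ be the unit vector in the $z$ direction.

\begin{proposition}\label{barrier}
If $\gamma<2/3$ is close enough to $2/3$, there are continuous functions $W^+,W^-\colon\R^6\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(B1)] $W^\pm=u(\cdot\pm e)$ in a neighbourhood of the segment $[-e,e]$.
\item[(B2)] $W^+>u$ on $\cl{u>0}$, and $W^-<u$ on $\cl{W^->0}$.
\item[(B3)] At each point of $\cl{W^+>0}\setminus\{-e\}$, $W^+$ is touched from above by a supersolution. At each point of $\cl{W^->0}\setminus\{e\}$, $W^-$ is touched from below by a subsolution.
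\item[(B4)] $W^\pm_\lambda\to u$ pointwise in $\{r>0\}$, as $\lambda\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\langle z\rangle=\max\{1,|z|\}$ and $\mathcal T_i=\{r<\sigma_i\langle z\rangle\}$. We will choose the constants $K$, $R$, $\sigma_1$, $\eta$ and $\sigma_2<\sigma_1$ in this order, all independent of $\gamma$. Only then do we take $\gamma$ close to $2/3$.

\medskip
\noindent\emph{Step 1: the inner barriers.} Let $p=\nu-1/2\in[2,5/2]$. Given $K\ge1$, take
\[
R=32K,\qquad\sigma_1=\min\left\{\frac{\sigma_0}2,\frac1{2R}\right\},
\]
so that $K\sigma_1^2\le1/4$. In $\mathcal T_1\cap\{|z|\ge R/2\}$, define
\[
\xi_0\coloneqq\left(\frac R{|z|}\right)^p\left(1-K\frac{r^2}{z^2}\right),\qquad Z\coloneqq z\pm\xi_0,\qquad W\coloneqq u(y,Z).
\]
Here $0<\xi_0\le8$. So $|Z|\ge|z|/2$, and Proposition \ref{asymp}(ii) applies at $(y,Z)$. Where $W>0$, we have
\[
\Delta W-f(W)=u_{zz}\left(|DZ|^2-1\right)+2u_{rz}Z_r+u_z\Delta Z,
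\]
with the derivatives of $u$ evaluated at $(y,Z)$. Put $\mu=ru_{rz}/u_z\ge-2$. Since $u_z$ is $(\beta-1)$-homogeneous,
\[
Zu_{zz}=(\beta-1-\mu)\,u_z.
\]
Let $a=R^p|z|^{-p-2}$. With absolute implicit constants,
\[
\partial_r\xi_0=-2Kra,\qquad\partial_z\xi_0=O(|z|a),\qquad\Delta\xi_0=-10Ka+O(a).
\]
Since $|z|a\le16/R$, we also have $|D\xi_0|^2\le CKz^2a^2\le C|z|a$. Hence $(|DZ|^2-1)/Z=O(a)$, and
\[
\pm\left(\Delta W-f(W)\right)\le a\,u_z\left[-K(4\mu+10)+C(1+|\mu|)\right].
\]
For $\mu\ge-2$, we have $4\mu+10\ge\frac23(1+|\mu|)$. We fix $K$ so large that the bracket is negative. Then $u(y,z+\xi_0)$ is a supersolution and $u(y,z-\xi_0)$ is a subsolution.

Note that $\xi_0>1$ on $\{|z|=R/2\}$. In $\overline{\mathcal T_1}$, define
\[
\xi\coloneqq\begin{cases}1,&|z|\le R/2,\\ \min\{1,\xi_0\},&|z|\ge R/2,\end{cases}\qquad\qquad W_{\rm in}^\pm\coloneqq u(y,z\pm\xi).
\]
For $|z|\ge R/2$, the cone is non-decreasing in $z$ on the segments involved. There, $W^+_{\rm in}$ is the minimum of $u(y,z+1)$ and $u(y,z+\xi_0)$, while $W^-_{\rm in}$ is the maximum of $u(y,z-1)$ and $u(y,z-\xi_0)$. Thus the inner barriers satisfy (B3) in $\mathcal T_1$.

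They also satisfy (B2). For $|z|\ge R/2$, this follows from Proposition \ref{asymp}(ii). For $|z|\le R/2$, we have $r\le1/4$, and it suffices to show that
\begin{equation}\label{shift}
u(y,z+1)>u(y,z)\qquad\text{if }r\le\tfrac13\text{ and }(y,z)\in\cl{u>0}.
\end{equation}
This is clear on the axis. For $r>0$, write $u=r^\beta V(z/r)$. By Proposition \ref{asymp}, $(V(\zeta)-1)/\varepsilon$ converges to $\zeta^3-\frac32\zeta$ in $C^1_{\rm loc}(\R)$. Together with part (ii) of that proposition, this shows that $V$ is strictly increasing on each component of $\{|\zeta|\ge1\}\cap\cl{V>0}$. It also shows that $V(\zeta+3)>V(\zeta)$ for $\zeta\in[-4,1]$, because
\[
(\zeta+3)^3-\zeta^3-\tfrac92\ge\tfrac94.
\]
The interval $[z/r,(z+1)/r]$ has length at least $3$. If it meets $(-1,1)$, it contains an interval of length $3$ that covers its intersection with $(-1,1)$. In either case, \eqref{shift} follows.

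\medskip
\noindent\emph{Step 2: the outer barriers.} Outside $\mathcal T_2$, define
\[
\Psi\coloneqq\eta\,|x|^{-1/2}\left(8+\log\frac{|x|}r\right),\qquad W^\pm_{\rm out}\coloneqq u\pm\varepsilon\,r^{-3/2}\Psi.
\]
Let $\Delta_3=\partial_{rr}+r^{-1}\partial_r+\partial_{zz}$. A direct computation gives
\[
\Delta\left(r^{-3/2}\Psi\right)=r^{-3/2}\left(\Delta_3\Psi-\frac9{4r^2}\Psi\right)
\]
and
\[
\Delta_3\Psi=\frac1{|x|^2}\left(\eta|x|^{-1/2}-\frac\Psi4\right)\le-\frac\Psi{8|x|^2}.
\]
Outside $\mathcal T_2$, we have $r\ge\sigma_2$ and $r\ge\sigma_2|x|/2$. By Proposition \ref{asymp}(i), both $u/r^\beta$ and $W_{\rm out}^\pm/r^\beta$ tend to $1$ uniformly there. Between $u$ and $W^\pm_{\rm out}$, therefore, $f'=-(9/4+o(1))r^{-2}$. We conclude that
\[
\pm\left(\Delta W^\pm_{\rm out}-f(W^\pm_{\rm out})\right)=\varepsilon\,r^{-3/2}\left(\Delta_3\Psi+o(1)\frac\Psi{r^2}\right)<0.
\]
For any fixed $\eta$ and $\sigma_2$, and $\gamma$ close enough to $2/3$, the outer barriers are thus positive and satisfy (B2) and (B3).

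\medskip
\noindent\emph{Step 3: gluing.} For $r>0$, we have
\[
\pm\left(W^\pm_{\rm in}-W^\pm_{\rm out}\right)=\varepsilon\,r^{-3/2}\left(D^\pm-\Psi\right),
\]
where
\[
D^\pm\coloneqq\pm\left(H_\gamma(y,z\pm\xi)-H_\gamma(y,z)\right).
\]
We claim that there are $c_0,C_0>0$, depending only on $R$, with the following property. For each fixed $\sigma\in(0,\sigma_1]$, and $\gamma$ close enough to $2/3$,
\begin{equation}\label{D}
c_0\langle z\rangle^{-1/2}\le D^\pm\le C_0\langle z\rangle^{-1/2}\qquad\text{on }\{r=\sigma\langle z\rangle\}.
\end{equation}
Indeed, for $|z|\le R/2$, the function $D^\pm$ converges uniformly to $3z^2\pm3z+1-\frac32r^2$. This lies between $\langle z\rangle^2/8$ and $7\langle z\rangle^2$. For $|z|\ge R/2$, we have
\[
D^\pm=\xi\,\partial_zH_\gamma(y,\tilde z),\qquad\text{with }|\tilde z-z|\le1.
\]
By homogeneity and Proposition \ref{asymp}(i), $\partial_zH_\gamma(y,\tilde z)$ is comparable to $|z|^{\nu-1}$. Moreover, $\xi$ is comparable to $(R/|z|)^p$, and $\nu-1-p=-1/2$. This proves \eqref{D}.

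On $\partial\mathcal T_1$, we have $\Psi\le\eta\,C(\sigma_1)\langle z\rangle^{-1/2}$. Fix $\eta$ so small that
\[
\Psi<c_0\langle z\rangle^{-1/2}\qquad\text{on }\partial\mathcal T_1.
\]
On $\partial\mathcal T_2$, either $|x|/r\ge\sigma_2^{-1/2}$ or $|x|\le2\sigma_2^{1/2}$. We can therefore fix $\sigma_2$ so small that
\[
\Psi>C_0\langle z\rangle^{-1/2}\qquad\text{on }\partial\mathcal T_2.
\]
Now set
\[
W^+\coloneqq\begin{cases}
W^+_{\rm in}&\text{in }\mathcal T_2,\\
\min\{W^+_{\rm in},W^+_{\rm out}\}&\text{in }\mathcal T_1\setminus\mathcal T_2,\\
W^+_{\rm out}&\text{outside }\mathcal T_1,
\end{cases}
\]
and define $W^-$ in the same way, with a maximum. By \eqref{D}, $W^\pm=W^\pm_{\rm out}$ near $\partial\mathcal T_1$, and $W^\pm=W^\pm_{\rm in}$ near $\partial\mathcal T_2$. Hence $W^\pm$ is continuous and satisfies (B1), (B2) and (B3).

Finally, if $r>0$, then $W^\pm_\lambda(x)$ equals either $u(x+se)$, with $|s|\le\lambda$, or
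\[
u(x)\pm\varepsilon\lambda^{\nu+1/2}r^{-3/2}\Psi(x).
\]
This gives (B4).
\end{proof}

\section{Minimality and free boundary singularities}\label{minimality}

We can now prove the main result.

\begin{theorem}\label{main}
There is $\gamma_0<2/3$ such that the following holds for every $\gamma\in(\gamma_0,2/3)$ and $\delta>0$. The functional \eqref{energy} has a $\beta$-homogeneous global minimizer $u$ in $\R^6$, with
\[
\{u=0\}=\{(y,z)\in\R^5\times\R\colon z\le-L|y|\}
\]
for some $L>0$. In every ball centred at the origin, $u$ is the only minimizer with its boundary values.
\end{theorem}

\begin{proof}
By scaling, we may keep the normalization of $\delta$ from Section \ref{cones}. Let $u$ be the cone from \eqref{family}, with $\gamma$ as in Proposition \ref{barrier}. Let $v$ be any minimizer in $B_1$ with $v=u$ on $\partial B_1$, and extend it by $u$ outside $B_1$. By homogeneity, it suffices to prove that $v=u$. Fix $\lambda_0>0$.

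\medskip
\noindent\emph{Upper bound.} Since $W^+(0)>0$, we have $W^+_\lambda\to\infty$ uniformly in $\overline B_1$, as $\lambda\to\infty$. By (B2) and compactness, there is $\theta<1$ such that
\begin{equation}\label{boundary}
u<\theta W^+_\lambda\qquad\text{on }\partial B_1\cap\cl{u>0},\quad\text{for all }\lambda\ge\lambda_0.
\end{equation}
For large $\lambda$, we have $v<\theta W^+_\lambda$ on the compact set $\mathcal P=\cl{v>0}\cap\overline B_1$. Suppose this fails for some $\lambda\ge\lambda_0$, and take the largest such $\lambda$. Then $v\le\theta W^+_\lambda$ in $\overline B_1$, with equality at some $x_0\in\mathcal P$.

If $x_0\in\partial B_1$, then \eqref{boundary} shows that $u$ vanishes near $x_0$. So, wherever $x_0$ lies, $v$ solves \eqref{pde} and satisfies $v\le\theta W_\lambda^+$ in a full neighbourhood of $x_0$. If $x_0\ne-\lambda e$, this contradicts (B3) and Lemma \ref{touch}(a). If $x_0=-\lambda e$, it contradicts (B1) and Lemma \ref{vertex}(a). Hence $v\le W^+_{\lambda_0}$ in $B_1$.

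\medskip
\noindent\emph{Lower bound.} Let $\mathcal P_\lambda=\cl{W^-_\lambda>0}\cap\overline B_1$. By (B1), $W^-$ vanishes near the origin, so $\mathcal P_\lambda$ is empty for large $\lambda$. By (B2) and compactness, there is $\theta>1$ such that
\[
\theta W^-_\lambda<u\qquad\text{on }\partial B_1\cap\mathcal P_\lambda,\quad\text{for all }\lambda\ge\lambda_0.
\]
Suppose that the inequality $\theta W^-_\lambda<v$ on $\mathcal P_\lambda$ fails for some $\lambda\ge\lambda_0$, and take the largest such $\lambda$. Then $\theta W^-_\lambda\le v$ in $\overline B_1$, with equality at some $x_0\in\mathcal P_\lambda\cap B_1$. If $x_0\ne\lambda e$, this contradicts (B3) and Lemma \ref{touch}(b). If $x_0=\lambda e$, it contradicts (B1) and Lemma \ref{vertex}(b). Hence $v\ge W^-_{\lambda_0}$ in $B_1$.

\medskip
Letting $\lambda_0\to0$ and using (B4), we obtain $v=u$ off the axis, and so everywhere.
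\end{proof}

\begin{corollary}
Let $n\ge6$ and $\gamma\in(\gamma_0,2/3)$. There is a global minimizer of \eqref{energy} in $\R^n$ whose contact set is convex, whose free boundary is an entire Lipschitz graph, and whose singular set is a linear subspace of dimension $n-6$.
\end{corollary}

\begin{proof}
Extend $u$ to $\R^6\times\R^{n-6}$ so that it is independent of the new variables. Given a competitor, use the minimality of $u$ on almost every six-dimensional slice, and integrate. The free boundary is $\{z=-L|y|\}$, which is smooth exactly where $y\ne0$.
\end{proof}

\begin{remark}
Constant $\gamma$ and $\delta$ satisfy all the hypotheses of \cite[Theorem 7.1]{ASTU}. Therefore, the singular set in that theorem cannot be removed by assuming that the free boundary is Lipschitz, or that the contact set is convex, however smooth the coefficients are.
\end{remark}

\end{document}
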